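\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{setup}[theorem]{Setup}

\DeclareMathOperator{\mods}{\mathsf{mod}}
\DeclareMathOperator{\rep}{\mathsf{rep}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\newcommand{\T}{\overline{\mathcal T}}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\op}{\mathrm{op}}

\title{Tame and wild in $\tau$-tilting theory}
\author{Claude}
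\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Drozd's tame--wild theorem for stable modules over an arbitrary finite-dimensional algebra over an algebraically closed field. Either the algebra is $E$-tame and all its moduli spaces of stable modules have dimension at most one, or it is strictly wild and these dimensions grow quadratically. In particular, a single two-parameter family of stable modules forces a full exact embedding of $\mods k\langle x,y\rangle$. We then show that the corresponding dichotomy for bricks is false. For every $t\geq 1$ we construct a nilpotent extension of the Kronecker algebra whose largest families of bricks have exactly $t$ parameters. For $t\geq2$ this algebra is neither brick-tame nor strictly wild.
\end{abstract}

\maketitle

\section{Introduction}

The $\tau$-tilting theory of \cite{air} describes torsion classes, wide subcategories and bricks over a finite-dimensional algebra $\Lambda$ in terms of projective presentations. It is best understood when $\Lambda$ is $\tau$-tilting finite, that is, has only finitely many bricks \cite{dij}. In that case Buan, Hanson and Marsh \cite{bhm} have shown how to lift $\tau$-exceptional sequences, and the flags of wide subcategories they define, from a factor algebra $\Lambda/I$ with $I\subseteq\rad\Lambda$. Outside this class, bricks and stable modules may occur in continuous families. A basic question is how large these families can be.

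For indecomposable modules the answer is Drozd's theorem \cite{drozd}: either they lie in one-parameter families in each dimension, or the algebra is wild. This does not answer the question above, since a wild algebra may have just one brick. The notion of wildness suited to bricks and wide subcategories requires a \emph{full} embedding. We work over an algebraically closed field $k$, and put $R=k\langle x,y\rangle$. The algebra $\Lambda$ is \emph{strictly wild} if there is a $\Lambda$-$R$-bimodule $T$, free of finite rank over $R$, such that $T\otimes_R-\colon\mods R\to\mods\Lambda$ is fully faithful.

There are three notions of tameness to compare with this. For a dimension vector $d$, let $b_\Lambda(d)$ be the number of parameters of the bricks of dimension vector $d$. Let $s_\Lambda(d)$ be the largest dimension of a moduli space of stable modules of dimension vector $d$, in the sense of King \cite{king}. We call $\Lambda$ \emph{brick-tame} if $b_\Lambda(d)\leq1$ for all $d$, and \emph{stably tame} if $s_\Lambda(d)\leq1$ for all $d$. It is \emph{$E$-tame} \cite{df,ai} if, for every $g$-vector, two general presentations have no extensions in the homotopy category. Our main result is the following.

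\begin{theorem}\label{thm:main1}
Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field. Exactly one of the following holds.
\begin{itemize}
\item[(T)] The algebra $\Lambda$ is $E$-tame and stably tame.
\item[(W)] The algebra $\Lambda$ is not $E$-tame, and there are a weight $\xi$ and a constant $c>0$ such that:
\begin{enumerate}[(a)]
\item $\Lambda$ is strictly wild, by an embedding of $\mods k\langle x,y\rangle$ into the category of $\xi$-semistable modules;
\item for infinitely many $d$, the $\xi$-stable modules of dimension vector $d$ depend on at least $c|d|^2$ parameters.
\end{enumerate}
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
An algebra which is not strictly wild is $E$-tame, and all its moduli spaces of stable modules have dimension at most one.
\end{corollary}

The conclusions of Corollary~\ref{cor:main} were known under stronger hypotheses. Tame algebras are $E$-tame, see \cite{py,ai}, and moduli spaces over brick-tame (or Schur-tame) algebras were described by Carroll and Chindris \cite{cc}. The closest earlier result for arbitrary algebras concerns the boundary between finite and infinite type. Mousavand and Paquette \cite{mp} proved that a lattice point outside the $g$-vector fan gives rise to an infinite family of stable modules of one dimension. Theorem~\ref{thm:main1} treats the boundary between tame and wild type. We know of no earlier result which, for an arbitrary algebra, produces a full embedding from the size of a family.

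Brick-tameness was studied by Bodnarchuk and Drozd \cite{bd}, who exhibited wild matrix problems that are brick-tame. The natural analogue of Drozd's theorem in their setting would say that every algebra is brick-tame or strictly wild. Our second result shows that this is false, and that it remains false if the number one in the definition of brick-tameness is replaced by any other constant.

\begin{theorem}\label{thm:main2}
For every $t\geq1$ there is a finite-dimensional algebra $\Lambda_t$ with an ideal $I\subseteq\rad\Lambda_t$ such that $\Lambda_t/I$ is the Kronecker algebra and the following hold.
\begin{enumerate}[(a)]
\item Every stable $\Lambda_t$-module is annihilated by $I$. In particular, $\Lambda_t$ is $E$-tame.
\item We have $b_{\Lambda_t}(d)\leq t$ for all $d$, with equality for $d=(2^{t-1},2^{t-1})$.
\end{enumerate}
Consequently, for $t\geq2$ the algebra $\Lambda_t$ is neither brick-tame nor strictly wild.
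\end{theorem}

By (a), the algebras $\Lambda_t$ and $\Lambda_t/I$ have the same wall-and-chamber structure, and so the same $g$-vector fan \cite{bst,asai}. Thus lifting from a factor algebra can leave this fan unchanged while creating families of bricks of any dimension.

The difficulty in Theorem~\ref{thm:main1} is that the members of a large family of stable modules need not have any extensions between them; see Section~\ref{ex1}. We therefore use the family only to find a weight, and pass to general presentations of its multiples, which can be deformed freely. We show that the factor module of smallest slope of such a presentation has, for suitable multiples, constant dimension under all extensions. This forces extensions between stable modules.

Several of the tools have precedents. The dimension counts are in the style of Schofield \cite{schofield} and Crawley-Boevey \cite{cb}. Stable factors of general presentations also appear in \cite{mp}, and their asymptotic behaviour is studied in \cite{fei,ai}. The use of a division algebra to prove a divisibility statement is modelled on the regularity lemma of Ivanyos, Qiao and Subrahmanyam \cite{iqs}. The right exactness of a torsion-free functor with values in a wide subcategory is used as in \cite[Prop.~5.4]{bhm}.

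Section~\ref{sec:background} fixes notation. Section~\ref{sec:count} contains the dimension counts and relates $E$-tameness to stable modules. In Section~\ref{sec:min} we study the factor module of smallest slope, and in Section~\ref{sec:wild} we prove Theorem~\ref{thm:main1}. Theorem~\ref{thm:main2} is proved in Section~\ref{sec:bricks}. We end with two conjectures and some examples.

\section{Background}\label{sec:background}

\subsection{General notions and stability}

All statements are Morita invariant, so we assume that $\Lambda$ is basic, with primitive orthogonal idempotents $e_1,\dots,e_n$. Modules are finite-dimensional left modules, and $D=\Hom_k(-,k)$. The dimension vector of $M$ is $d=(\dim e_iM)_i$, and we put $|d|=\dim M$. A \emph{brick} is a module with endomorphism ring $k$.

A \emph{weight} is a vector $\theta\in\mathbb Q^n$. We write $\theta(M)=\theta(d)=\sum_i\theta_id_i$. The function $\dim$ is a weight. Set
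$$
\T_\theta=\{M\mid\theta(N)\geq0\text{ for every factor module $N$ of $M$}\},\qquad
\W_\theta=\{M\in\T_\theta\mid\theta(M)=0\}.
$$
Then $\T_\theta$ is closed under factor modules and extensions, and $\W_\theta$ is the wide subcategory of \emph{$\theta$-semistable} modules \cite{king}. A submodule $L$ of a $\theta$-semistable module satisfies $\theta(L)\leq0$, with equality if and only if $L\in\W_\theta$. The simple objects of $\W_\theta$ are the \emph{$\theta$-stable} modules. They are bricks, and there are no nonzero maps between nonisomorphic ones.

\begin{lemma}\label{lem:w}
Let $\theta$ be a weight and $M\in\T_\theta$.
\begin{enumerate}[(a)]
\item There is a largest factor module $w_\theta(M)$ of $M$ on which $\theta$ vanishes. It lies in $\W_\theta$, and every map from $M$ to a module in $\W_\theta$ factors through it.
\item Up to isomorphism, only finitely many $\theta$-stable modules $C$ satisfy $\Hom(M,C)\neq0$.
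\item If $M'\to M\to M''\to0$ is exact with terms in $\T_\theta$, then $w_\theta(M')\to w_\theta(M)\to w_\theta(M'')\to0$ is exact.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\theta(M/L)=\theta(M/L')=0$, then $\theta(M/(L\cap L'))=-\theta(M/(L+L'))\leq0$, so this number is zero. Hence $w_\theta(M)$ exists, and it lies in $\W_\theta$ by definition. The image of a map from $M$ to a semistable module has weight both $\geq0$ and $\leq0$. This proves (a). A module $C$ as in (b) is then a composition factor of $w_\theta(M)$ in $\W_\theta$. For (c), the cokernel of $w_\theta(M')\to w_\theta(M)$ lies in $\W_\theta$ and has the universal property of $w_\theta(M'')$.
\end{proof}

The \emph{slope} of a nonzero module $N$ is $\theta(N)/\dim N$. Let $\mu$ be the smallest slope of a nonzero factor module of $M\neq0$, and put $\xi=\theta-\mu\dim$. Then $M\in\T_\xi$, and $w_\xi(M)$ is the largest factor module of slope $\mu$. In particular $M$ has a $\xi$-stable factor module, and this has slope $\mu$.

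\subsection{Presentations}

For $\theta\in\mathbb Z^n$, put $P_0=\bigoplus_{\theta_i>0}(\Lambda e_i)^{\theta_i}$ and $P_1=\bigoplus_{\theta_i<0}(\Lambda e_i)^{-\theta_i}$. Thus
$$
\theta(N)=\dim\Hom(P_0,N)-\dim\Hom(P_1,N).
$$
Let $H(\theta)=\Hom(P_1,P_0)$, and write $M_f=\coker f$ for $f\in H(\theta)$. For $f,f'\in H(\theta)$, the space of degree one morphisms from the complex $f$ to the complex $f'$ in the homotopy category is
$$
E(f,f')=\coker\bigl(\Hom(P_0,M_{f'})\xrightarrow{\ -\circ f\ }\Hom(P_1,M_{f'})\bigr).
$$
The algebra $\Lambda$ is \emph{$E$-tame} if for every $\theta\in\mathbb Z^n$ there are $f,f'\in H(\theta)$ with $E(f,f')=0$.

For a fixed $d$, the set of $f\in H(\theta)$ such that $M_f$ has a factor module of dimension vector $d$ is closed. Indeed, it is the projection of a closed subset of the product of $H(\theta)$ with a Grassmannian of submodules of $P_0$. Hence the condition $M_f\in\T_\theta$ is open. We call $\theta$ \emph{deficient} if no $f\in H(\theta)$ satisfies it.

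\subsection{Families of modules}

Let $\rep(\Lambda,d)$ be the variety of modules of dimension vector $d$, with its action of $\GL(d)=\prod_i\GL_{d_i}$. The orbit of $N$ has dimension $\dim\GL(d)-\dim\End(N)$. The \emph{number of parameters} of a nonempty $\GL(d)$-invariant constructible set $\Z$ of bricks is
$$
p(\Z)=\dim\Z-\dim\GL(d)+1.
$$
The bricks, and the $\theta$-stable modules for a fixed $\theta$, form open subsets of $\rep(\Lambda,d)$. We let $b_\Lambda(d)$ be the number of parameters of the first set. We let $s_\Lambda(d)$ be the maximum over $\theta$ of the number of parameters of the second, which is the dimension of the corresponding moduli space. These numbers are taken to be zero when the sets are empty.

The simple $R$-modules of dimension $r$ depend on $r^2+1$ parameters. Hence $b_\Lambda$ is unbounded when $\Lambda$ is strictly wild.

\section{Counting presentations}\label{sec:count}

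All estimates in this section come from the following count.

\begin{lemma}\label{lem:count}
Let $\theta\in\mathbb Z^n$, and let $\Z\subseteq\rep(\Lambda,d)$ be a nonempty invariant constructible set. Let $H_\Z$ be the set of $f\in H(\theta)$ such that $M_f$ has a factor module in $\Z$. Then $H_\Z$ is constructible, and
$$
\codim H_\Z\geq\dim\GL(d)-\dim\Z-\theta(d).
$$
The right-hand side equals $\dim\End(N)-\theta(N)$ if $\Z$ is the orbit of $N$. It equals $1-p(\Z)-\theta(d)$ if $\Z$ consists of bricks.
\end{lemma}

\begin{proof}
Let $Y$ be the set of triples $(N,\pi,f)$, where $N\in\Z$, the map $\pi\colon P_0\to N$ is surjective, and $f\in H(\theta)$ satisfies $\pi f=0$. For given $(N,\pi)$, the map $f\mapsto\pi f$ from $H(\theta)$ to $\Hom(P_1,N)$ is surjective, since $P_1$ is projective. Therefore
$$
\dim Y\leq\dim\Z+\dim\Hom(P_0,N)+\dim H(\theta)-\dim\Hom(P_1,N)=\dim\Z+\theta(d)+\dim H(\theta).
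$$
The group $\GL(d)$ acts on $Y$ without changing $f$. All stabilizers are trivial because $\pi$ is surjective. So every fibre of the surjection $Y\to H_\Z$ has dimension at least $\dim\GL(d)$.
\end{proof}

\begin{lemma}\label{lem:codim}
Let $\theta\in\mathbb Z^n$, and let $C$ and $C'$ be nonisomorphic $\theta$-stable modules. For all large $m$, the following hold.
\begin{enumerate}[(a)]
\item The set of $f\in H(m\theta)$ with $\Hom(M_f,C)\neq0$ has codimension at least one.
\item The set of $f\in H(m\theta)$ with $\Hom(M_f,C)\neq0$ and $\Hom(M_f,C')\neq0$ has codimension at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=C$ in case (a) and $N=C\oplus C'$ in case (b). For $f$ in the set considered, there is a map $M_f\to N$ all of whose components are nonzero. Let $L$ be its image. Either $\theta(L)\leq-1$, or $L$ is a subobject of $N$ in $\W_\theta$, and then $L=N$.

The dimension vector $d$ of $L$ lies in a finite set independent of $m$. We apply Lemma~\ref{lem:count} to the weight $m\theta$. Taking $\Z=\rep(\Lambda,d)$ shows that the first case occurs in codimension at least $m$ minus a constant. Taking for $\Z$ the orbit of $N$ shows that the second occurs in codimension at least $\dim\End(N)$, which is $1$ in (a) and $2$ in (b).
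\end{proof}

\begin{proposition}\label{prop:deficient}
Let $\theta\in\mathbb Z^n$, and suppose that the $\theta$-stable modules of some dimension vector $d$ depend on at least two parameters. Then $m\theta$ is deficient for all large $m$.
\end{proposition}

\begin{proof}
Let $\Z$ be an irreducible component of the $\theta$-stable locus with $p(\Z)\geq2$. Choose nonisomorphic members $C_1,C_2$ of $\Z$, and take $m$ large enough for Lemma~\ref{lem:codim} to apply to them. Put $H=H(m\theta)$. Since $\theta(d)=0$, the formula
$$
\delta(f,C)=\det\bigl(\Hom(P_0^m,C)\xrightarrow{\ -\circ f\ }\Hom(P_1^m,C)\bigr)
$$
defines a regular function on the irreducible variety $H\times\Z$. It vanishes exactly when $\Hom(M_f,C)\neq0$.

The matrices here have positive size. Otherwise $\theta$ would vanish on all composition factors of $C$, making the stable module $C$ simple, and contradicting $p(\Z)\geq2$. Hence $\delta(0,C)=0$. On the other hand, $\delta$ is not identically zero, by Lemma~\ref{lem:codim}(a). So its zero set has an irreducible component $Y$ of codimension one.

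The projection $Y\to H$ is dominant. If it were not, we would have $Y=H'\times\Z$ for a hypersurface $H'$ in $H$. Then $\Hom(M_f,C_1)$ and $\Hom(M_f,C_2)$ would both be nonzero for all $f\in H'$, contrary to Lemma~\ref{lem:codim}(b).

Thus, for $f$ in a dense subset of $H$, the fibre of $Y$ over $f$ has dimension at least $\dim\Z-1\geq\dim\GL(d)$. This exceeds the dimension of any orbit, so $\Hom(M_f,C)\neq0$ for infinitely many nonisomorphic $\theta$-stable modules $C$. By Lemma~\ref{lem:w}(b), we have $M_f\notin\T_\theta$. Since this is a closed condition, it holds for all $f\in H$.
\end{proof}

\begin{proposition}\label{prop:tame}
The following are equivalent:
\begin{enumerate}[(a)]
\item $\Lambda$ is $E$-tame;
\item no $\theta\in\mathbb Z^n$ is deficient;
\item $\Lambda$ is stably tame.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $E(f,f')=0$. Since $P_1$ is projective, the map $\Hom(P_0,N)\to\Hom(P_1,N)$ induced by $f$ is then surjective for each factor module $N$ of $M_{f'}$. Hence $M_{f'}\in\T_\theta$, and (a) implies (b). Proposition~\ref{prop:deficient} shows that (b) implies (c), as a weight can be rescaled to be integral.

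Suppose that $\theta$ is deficient. Then every $M_f$ has a factor module $C$ of negative slope $\mu$ which is stable for $\theta-\mu\dim$. There are finitely many possible dimension vectors $d$ for $C$, and $d$ determines $\mu$. So for one of the corresponding stable loci $\Z$ the set $H_\Z$ has codimension zero. Lemma~\ref{lem:count} gives $p(\Z)\geq1-\theta(d)\geq2$. Hence (c) implies (b).

Finally, assume (c). The duality $D$ preserves stability up to the sign of the weight. Hence (c), and therefore (b), holds for both $\Lambda$ and $\Lambda^{\op}$. Let $\theta\in\mathbb Z^n$, and choose $f'\in H(\theta)$ with $M=M_{f'}\in\T_\theta$. Let $C_1,\dots,C_r$ be the composition factors of $w_\theta(M)$ in $\W_\theta$.

The functor $(-)^*=\Hom_\Lambda(-,\Lambda)$ identifies $H(\theta)$ with the space $H(-\theta)$ for $\Lambda^{\op}$. Put $L_f=\coker f^*$. By (b) and Lemma~\ref{lem:count} for $\Lambda^{\op}$, a general $f$ has the following two properties: $L_f\in\T_{-\theta}$, and no $DC_i$ is a factor module of $L_f$. Equivalently, all submodules of $DL_f$ have $\theta\leq0$, and no $C_i$ is a submodule of $DL_f$.

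The image of a nonzero map $M\to DL_f$ would have weight zero. It would thus be a nonzero factor of $w_\theta(M)$ in $\W_\theta$, and would contain some $C_i$. So there is no such map. Since $\Hom(P,M)\cong P^*\otimes_\Lambda M$ for projective $P$, we obtain
$$
DE(f,f')\cong D(L_f\otimes_\Lambda M)\cong\Hom(M,DL_f)=0.
$$
This proves (a).
\end{proof}

\section{The factor module of smallest slope}\label{sec:min}

By Propositions~\ref{prop:tame} and~\ref{prop:deficient}, the following applies to every algebra which is not $E$-tame.

\begin{setup}\label{setup}
Let $\theta\in\mathbb Z^n$ be such that $m\theta$ is deficient for all large $m$. Fix a prime $\ell$ different from the characteristic of $k$. In what follows $m$ is a large power of $\ell$, and $H_m=H(m\theta)=\Hom(P_1^m,P_0^m)$. Slopes are taken with respect to $\theta$.
\end{setup}

Let $Q_m$ be the set of those $d$ such that $M_f$ has a factor module of dimension vector $d$ for \emph{every} $f\in H_m$. By closedness, there is a dense open subset $H_m^\circ$ of $H_m$ on which the dimension vectors of the factor modules of $M_f$ are exactly the elements of $Q_m$. For $f\in H_m^\circ$, let $\mu_m$ be the smallest slope of a nonzero factor module of $M_f$. Let $d_m$ be the dimension vector of the largest factor module of this slope. Both are determined by $Q_m$, and so are independent of $f$. We have $\mu_m<0$ and $d_m\in Q_m$.

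\begin{lemma}\label{lem:div}
In Setup~\ref{setup}, we have $d_m\in m\mathbb Z^n$.
\end{lemma}

\begin{proof}
Let $\zeta\in k$ be a primitive $m$th root of unity. The ring of fractions of $k\langle u,v\rangle/(vu-\zeta uv)$ is a central division algebra of degree $m$ over the field $k(u^m,v^m)$. Let $F$ be the perfect closure of this field. A central division algebra remains a division algebra under a field extension of degree prime to its own \cite[\S4.5]{gs}. So extending scalars gives a central division algebra $\mathbb D$ of degree $m$ over $F$. Let $K$ be an algebraic closure of $F$, and fix an isomorphism of $\mathbb D\otimes_FK$ with the algebra $\mathrm{Mat}_m(K)$ of $m\times m$ matrices.

The closed subsets used to define $H_m^\circ$ are images of projective morphisms. Their description is therefore unchanged by extension of scalars from $k$ to $K$. Now $H(\theta)\otimes_k\mathbb D$ is an $F$-form of the vector space
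$$
H(\theta)\otimes_k\mathrm{Mat}_m(K)=H_m\otimes_kK,
$$
and is Zariski dense in it because $F$ is infinite. So it contains a $K$-point $f$ of $H_m^\circ$.

Regard $f$ as a map $P_1\otimes_k\mathbb D\to P_0\otimes_k\mathbb D$ of $\Lambda$-$\mathbb D$-bimodules, and let $L$ be its cokernel. Then $L\otimes_FK\cong M_f^m$ as a module over $\Lambda\otimes_kK$. Put $\xi=\theta-\mu_m\dim$, and consider the kernel of
$$
L\otimes_FK\longrightarrow w_\xi(L\otimes_FK)\cong w_\xi(M_f)^m.
$$
By Lemma~\ref{lem:w}(a), this kernel is preserved by all endomorphisms, and hence by $\mathbb D$. It is also preserved by $\mathrm{Gal}(K/F)$, since it is the smallest submodule whose quotient has $\xi$-weight zero. As $F$ is perfect, it equals $L'\otimes_FK$ for a sub-bimodule $L'$ of $L$.

Each $e_i(L/L')$ is a vector space over $\mathbb D$, so its dimension over $F$ is divisible by $m^2$. This dimension is $m(d_m)_i$, and the claim follows.
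\end{proof}

\begin{proposition}\label{prop:stable-range}
In Setup~\ref{setup}, we have $\mu_{\ell m}=\mu_m$ and $d_{\ell m}=\ell d_m$ for all large powers $m$ of $\ell$.
\end{proposition}

\begin{proof}
Let $f\in H_m^\circ$. The direct sum of $\ell$ copies of $f$ lies in $H_{\ell m}$, so $M_f^\ell$ has a factor module of dimension vector $d_{\ell m}$. With $\xi=\theta-\mu_m\dim$ we have $M_f^\ell\in\T_\xi$, and hence $\mu_{\ell m}\geq\mu_m$. If equality holds, this factor module is a factor of $w_\xi(M_f)^\ell$, so $d_{\ell m}\leq\ell d_m$ coordinatewise.

By Lemma~\ref{lem:div}, the vectors $d_m/m$ are integral. They are bounded by the dimension vector of $P_0$, so they lie in a finite set. The nondecreasing sequence $\mu_m=\theta(d_m)/|d_m|$ therefore takes finitely many values, and is eventually constant. From then on $d_m/m$ is nonincreasing, and so it is eventually constant too.
\end{proof}

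From now on $m$ is large enough for Proposition~\ref{prop:stable-range} to hold. We write $\mu<0$ for the common value of the $\mu_m$, and put
$$
\xi=\theta-\mu\dim,\qquad w=w_\xi.
$$
The next result turns the numerical statement above into an exactness property.

\begin{proposition}\label{prop:exact}
Let $f,f'\in H_m^\circ$, let $h\in H_m$ be arbitrary, and put
$$
g=\begin{pmatrix}f'&h\\0&f\end{pmatrix}\in H_{2m}.
$$
Then $M_g\in\T_\xi$, and the natural maps form a short exact sequence
$$
0\longrightarrow w(M_{f'})\longrightarrow w(M_g)\longrightarrow w(M_f)\longrightarrow0.
$$
\end{proposition}

\begin{proof}
There is an exact sequence $M_{f'}\to M_g\to M_f\to0$. Hence $M_g\in\T_\xi$, and Lemma~\ref{lem:w}(c) gives exactness except on the left.

The direct sum of $g$ and $\ell-2$ copies of $f$ lies in $H_{\ell m}$. Its cokernel therefore has a factor module of dimension vector $d_{\ell m}=\ell d_m$. As $\xi(d_m)=0$, this is a factor module of $w(M_g)\oplus w(M_f)^{\ell-2}$. It follows that
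$$
\dim w(M_g)\geq2|d_m|=\dim w(M_{f'})+\dim w(M_f),
$$
so the left-hand map is injective.
\end{proof}

\section{Strict wildness}\label{sec:wild}

\subsection{Extensions between stable modules}

We keep the notation of Section~\ref{sec:min}.

\begin{proposition}\label{prop:ext}
Let $f,f'\in H_m^\circ$, and let $C'$ be a $\xi$-stable factor module of $M_{f'}$. Then $\Ext^1(w(M_f),C')\neq0$.
\end{proposition}

\begin{proof}
Suppose that this group vanishes. Let $\pi$ be the composite of the surjections
$$
P_0^m\to M_{f'}\to w(M_{f'})\to C'.
$$
Let $h\in H_m$, and form $g$ as in Proposition~\ref{prop:exact}. By that proposition and our assumption, the map $w(M_{f'})\to C'$ extends to $w(M_g)$. Hence there is a map $\pi'\colon P_0^m\to C'$ with $(\pi\ \ \pi')\,g=0$. In particular, $\pi h=-\pi'f$.

Every map $P_1^m\to C'$ has the form $\pi h$, since $\pi$ is surjective. So composition with $f$ maps $\Hom(P_0^m,C')$ onto $\Hom(P_1^m,C')$, and $\theta(C')\geq0$. But $\xi(C')=0$ means that $\theta(C')=\mu\dim C'<0$, a contradiction.
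\end{proof}

\begin{corollary}\label{cor:star}
There are pairwise nonisomorphic $\xi$-stable modules $C_0,C_1,C_2,\dots$ such that $\Ext^1(C_0,C_i)\neq0$ for all $i\geq1$.
\end{corollary}

\begin{proof}
For each $f'\in H_m^\circ$ choose a $\xi$-stable factor module $C'$ of $M_{f'}$. We have $\theta(C')<0$. By Lemma~\ref{lem:count}, a fixed $C'$ can therefore occur only for $f'$ in a set of positive codimension. So infinitely many isomorphism classes occur.

Fix $f\in H_m^\circ$. By Proposition~\ref{prop:ext}, for each $C'$ some composition factor $C$ of $w(M_f)$ in $\W_\xi$ satisfies $\Ext^1(C,C')\neq0$. There are finitely many such factors, so one of them, say $C_0$, serves for infinitely many $C'$. We discard the class of $C_0$ if it is among these.
\end{proof}

\subsection{The embedding}

The following is the classical five-subspace construction, carried out inside a wide subcategory as in Ringel's process of simplification \cite{ringel}.

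\begin{lemma}\label{lem:embed}
Let $C_0,\dots,C_5$ be pairwise Hom-orthogonal bricks with $\Ext^1(C_0,C_i)\neq0$ for $1\leq i\leq5$. Then $\Lambda$ is strictly wild, by a functor whose values are filtered by the $C_i$.
\end{lemma}

\begin{proof}
Choose derivations $\delta_i\colon\Lambda\to\Hom_k(C_0,C_i)$ representing nonzero classes $\eta_i\in\Ext^1(C_0,C_i)$. For a left $R$-module $V$, define $\alpha_1,\dots,\alpha_5\colon V^2\to V$ by sending $(v,v')$ to
$$
v,\qquad v',\qquad v+v',\qquad v+xv',\qquad v+yv',
$$
respectively. Let $\Phi(V)$ be the vector space $\bigl(\bigoplus_{i=1}^5C_i\otimes V\bigr)\oplus(C_0\otimes V^2)$. We let $\Lambda$ act naturally on the first summand, and on the second by
$$
a(c\otimes z)=ac\otimes z+\sum_{i=1}^5\delta_i(a)(c)\otimes\alpha_i(z).
$$
Then $\Phi\cong\Phi(R)\otimes_R-$, and $\Phi(R)$ is free of finite rank over $R$. The module $\Phi(V)$ is the extension of $C_0\otimes V^2$ by $\bigoplus_iC_i\otimes V$ with class $\sum_i\eta_i\otimes\alpha_i$. Clearly $\Phi$ is faithful.

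Let $\varphi\colon\Phi(V)\to\Phi(V')$ be a homomorphism. Since the $C_i$ are orthogonal bricks, $\varphi$ preserves the first summand, and it induces linear maps $\varphi_0\colon V^2\to V'^2$ and $\varphi_i\colon V\to V'$. Comparing extension classes gives $\varphi_i\alpha_i=\alpha_i\varphi_0$.

The equations for $i=1,2,3$ show that $\varphi_1=\varphi_2=\varphi_3$ is a single map $\psi$, and that $\varphi_0=\psi\oplus\psi$. Those for $i=4,5$ show that $\varphi_4=\varphi_5=\psi$, and that $\psi$ commutes with $x$ and $y$. Finally, $\varphi-\Phi(\psi)$ factors through a map $C_0\otimes V^2\to\bigoplus_iC_i\otimes V'$, and so is zero. Hence $\Phi$ is full.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
The two alternatives exclude each other. If $\Lambda$ is $E$-tame, then (T) holds by Proposition~\ref{prop:tame}. Otherwise we are in Setup~\ref{setup}, and we take $\xi$ as in Section~\ref{sec:min}. Part (a) of (W) follows from Corollary~\ref{cor:star} and Lemma~\ref{lem:embed}.

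For part (b), let $m$ be any large power of $\ell$. Every $M_f$ with $f\in H_m^\circ$ has a $\xi$-stable factor module. Its dimension vector $d$ satisfies $\theta(d)=\mu|d|$ and $|d|\leq m\dim P_0$. So for one such $d$, with $\xi$-stable locus $\Z$, the set $H_\Z$ has codimension zero in $H_m$. Lemma~\ref{lem:count}, for the weight $m\theta$, gives
$$
p(\Z)\geq1+m|\mu||d|\geq\frac{|\mu|}{\dim P_0}\,|d|^2.
$$
The first inequality also shows that $p(\Z)$ tends to infinity with $m$. Hence infinitely many different $d$ arise.
\end{proof}

\section{Bricks over extensions of the Kronecker algebra}\label{sec:bricks}

Fix $q\in k\setminus\{0,1\}$. The quiver of $\Lambda_t$ has vertices $1$ and $2$, two arrows $a_0,b_0\colon1\to2$, and, for $1\leq i<t$, two loops $a_i,b_i$ at each vertex. For $i\geq 1$ we use the same letter for the sum of the two loops with that name. We call $a_i$ and $b_i$ the generators of \emph{level} $i$. The relations are as follows:
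\begin{itemize}
\item the product of any two generators of the same level is zero;
\item $b_ig=q\,gb_i$ whenever $g$ has level $i+1$;
\item all other pairs of generators of different levels commute.
\end{itemize}
A monomial containing two generators of the same level is zero, so $\Lambda_t$ is finite-dimensional. Let $I$ be the ideal generated by the loops. The Kronecker algebra $\Lambda_1$ is both a subalgebra of $\Lambda_t$ and the factor algebra $\Lambda_t/I$.

We recall some standard facts about Kronecker modules. In this section the \emph{slope} of $X\neq0$ is $\dim e_1X/\dim X$, and $X$ is \emph{slope-semistable} if no submodule has larger slope. The slope-semistable modules of a given slope form, together with zero, a wide subcategory. For slope $1/2$ this is the category of regular modules, a product of homogeneous tubes indexed by $k\cup\{\infty\}$. If $X$ and $Y$ have slopes $u$ and $v$, the Euler form gives
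\begin{equation}\label{eq:euler}
\dim\Hom(X,Y)\geq\dim X\cdot\dim Y\cdot(1-3u-v+4uv).
\end{equation}
The last factor is an affine function of $v$. It equals $(1-2u)^2$ at $v=u$, and $u$ at $v=1$.

\begin{lemma}\label{lem:brick1}
Let $B$ be a brick over $\Lambda_t$. Then $B$ is slope-semistable as a $\Lambda_1$-module. If $IB\neq0$, then $a_0$ and $b_0$ are isomorphisms $e_1B\to e_2B$, and $B$ is not stable for any weight.
\end{lemma}

\begin{proof}
Let $B^\sigma$ be the Kronecker module obtained from $B$ by multiplying $b_0$ by $q$. It has the same submodules as $B$. Each generator of positive level is a $\Lambda_1$-homomorphism from $B$ or $B^\sigma$ to $B$. Hence the Harder--Narasimhan filtration of the Kronecker module $B$ consists of $\Lambda_t$-submodules.

Let $B^+$ be its first term, of slope $v$, and let $B^-$ be its last factor, of slope $u\leq v$. Put
$$
X=B^-/IB^-,\qquad Y=\{z\in B^+\mid Iz=0\}.
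$$
These are nonzero since $I$ is nilpotent. They are, respectively, a cokernel and a kernel of maps between slope-semistable modules of equal slope. So they are slope-semistable, of slopes $u$ and $v$. A nonzero $\Lambda_1$-homomorphism $X\to Y$ gives a nonzero endomorphism $B\to X\to Y\to B$, which must be invertible. Therefore
\begin{equation}\label{eq:key}
\Hom(X,Y)\neq0\quad\Longrightarrow\quad u=v\ \text{ and }\ IB=0.
\end{equation}

Suppose that $u<v$. If $v<1$, the right-hand side of \eqref{eq:euler} is positive, contradicting \eqref{eq:key}. If $v=1$, the simple module $S_1$ is a submodule of $B$. It is also a factor module of $B$, since $e_1B\neq0$ and only loops end at vertex $1$. Then $B\cong S_1$, contradicting $u<v$. Hence $u=v$, and $B$ is slope-semistable.

Now let $IB\neq0$. Then $Y$ is a proper nonzero submodule whose dimension vector is proportional to that of $B$, so $B$ is not stable. Moreover $\Hom(X,Y)=0$ by \eqref{eq:key}, so $u=1/2$ by \eqref{eq:euler}. Decompose the regular module $B$ into its part in the tube at $0$, its part in the tube at $\infty$, and the rest. Twisting by $\sigma$ preserves these three classes, so this is a decomposition of $\Lambda_t$-modules and only one part is nonzero. If $B$ lay in a single tube, then so would $X$ and $Y$, giving $\Hom(X,Y)\neq0$. So $B$ has no part at $0$ or $\infty$, which means that $a_0$ and $b_0$ are invertible.
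\end{proof}

Let $t\geq2$. For $\lambda\in k^\times$ and a $\Lambda_{t-1}$-module $V$, define a $\Lambda_t$-module $B(\lambda,V)$ as follows. Place the vector space $V$ at both vertices. Let $a_0$ be the identity, and let $b_0$ act as $\lambda$ on $e_1V$ and as $q\lambda$ on $e_2V$. For $i\geq1$, let $a_i$ and $b_i$ act on each copy of $V$ as $a_{i-1}$ and $b_{i-1}$ act on $V$. The relations of $\Lambda_t$ are satisfied. Since $q\lambda\neq\lambda$, a linear map commuting with $b_0$ preserves $e_1V$ and $e_2V$. It follows that the functor $B(\lambda,-)$ is fully faithful.

\begin{proposition}\label{prop:brick2}
Every brick $B$ over $\Lambda_t$ with $IB\neq0$ is isomorphic to $B(\lambda,V)$ for some $\lambda\in k^\times$ and some brick $V$ over $\Lambda_{t-1}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:brick1}, we may use $a_0$ to identify $e_1B$ and $e_2B$ with one vector space $V$. Then $b_0$ becomes an invertible operator $\beta$ on $V$, and each generator of positive level acts in the same way at both vertices. The endomorphisms of $B$ are the operators on $V$ commuting with $\beta$ and with these generators.

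Each generator $g$ of positive level satisfies $\beta g\beta^{-1}\in\{g,qg\}$. Being an eigenvector for conjugation by $\beta$, it commutes with the unipotent part of $\beta$. This unipotent part is thus an endomorphism of $B$, and so is the identity. Hence $V$ is the sum of the eigenspaces $V_\lambda$ of $\beta$. The generators $a_1$ and $b_1$ map $V_\lambda$ to $V_{q\lambda}$, and those of higher level preserve each $V_\lambda$.

Put $J=a_1V+b_1V$. This subspace is preserved by $\beta$ and by the generators of level at least two, and is annihilated by $a_1$ and $b_1$. We claim that if $J\cap V_\lambda\neq0$, then $a_1$ and $b_1$ vanish on $V_\lambda$.

Suppose not, so that $V_\lambda\not\subseteq J$. The generators of level at least two generate a nilpotent algebra of operators. So there is a nonzero $z\in J\cap V_\lambda$ annihilated by all generators of positive level. For the same reason, there is a nonzero linear form $\phi$ on $V$ which vanishes on $J$, on the eigenspaces other than $V_\lambda$, and on the images of all generators of level at least two. The operator $v\mapsto\phi(v)z$ is then a nonzero endomorphism of $B$. Its square is zero, since $z\in J$. This contradiction proves the claim.

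If $a_1$ and $b_1$ vanish on $V$, then $V$ is a single eigenspace $V_\lambda$, because $B$ is indecomposable. Otherwise choose $\lambda$ such that they do not both vanish on $V_\lambda$. By the claim, $J\cap V_\lambda=0$, and $a_1$ and $b_1$ vanish on $V_{q\lambda}$. Hence $V_\lambda\oplus V_{q\lambda}$ and the sum of the remaining eigenspaces both define submodules of $B$. So in either case $V=V_\lambda\oplus V_{q\lambda}$.

Setting $e_1V=V_\lambda$ and $e_2V=V_{q\lambda}$, and lowering all positive levels by one, makes $V$ a $\Lambda_{t-1}$-module with $B\cong B(\lambda,V)$. It is a brick since $B(\lambda,-)$ is fully faithful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Stable modules are bricks, so they are annihilated by $I$, by Lemma~\ref{lem:brick1}. Thus $\Lambda_t$ is stably tame, and it is $E$-tame by Proposition~\ref{prop:tame}. This proves (a).

We prove (b) by induction on $t$, the case $t=1$ being the Kronecker algebra. Let $t\geq2$. Let $\mathcal B$ be the variety of bricks over $\Lambda_{t-1}$ of dimension vector $d$, assumed nonempty, and put $d'=(|d|,|d|)$. Consider the morphism
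$$
\GL(d')\times k^\times\times\mathcal B\longrightarrow\rep(\Lambda_t,d'),\qquad(\gamma,\lambda,V)\longmapsto\gamma\cdot B(\lambda,V).
$$
Its image $\Z_d$ consists of bricks. In a nonempty fibre, $\lambda$ takes finitely many values. For each of them $V$ runs through one $\GL(d)$-orbit, and for each $V$ the element $\gamma$ is determined up to a scalar. So all nonempty fibres have dimension $\dim\GL(d)$, and
$$
p(\Z_d)=1+\dim\mathcal B-\dim\GL(d)+1=1+b_{\Lambda_{t-1}}(d).
$$
By Proposition~\ref{prop:brick2}, every brick over $\Lambda_t$ of a given dimension vector is a Kronecker brick or lies in one of finitely many sets $\Z_d$. Hence $b_{\Lambda_t}\leq t$. Taking $d=(2^{t-2},2^{t-2})$ gives equality at $d'=(2^{t-1},2^{t-1})$.

Since $b_{\Lambda_t}$ is bounded, $\Lambda_t$ is not strictly wild. For $t\geq2$ it is not brick-tame.
\end{proof}

\section{Conjectures}

We record two natural strengthenings of our results, neither of which is proved here.

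\subsection{The growth of families of bricks}

Theorem~\ref{thm:main2} leaves open how fast $b_\Lambda$ can grow when $\Lambda$ is not strictly wild. In our construction each new parameter doubles the dimension. This suggests the following replacement for the brick dichotomy, whose bound is attained by the algebras $\Lambda_t$.

\begin{conjecture}
If $\Lambda$ is not strictly wild, then $b_\Lambda(d)\leq\log_2|d|$ for every nonzero $d$.
\end{conjecture}

\subsection{Embeddings of moduli spaces}

The functor in Theorem~\ref{thm:main1} sends simple $R$-modules to bricks which are $\xi$-semistable but not $\xi$-stable.

\begin{conjecture}
In case \textup{(W)}, there are a weight $\theta$ and a fully faithful exact functor $\mods R\to\mods\Lambda$ sending every simple module to a $\theta$-stable module.
\end{conjecture}

\section{Examples}

\subsection{Example 1}\label{ex1}

Let $\Lambda$ be the Beilinson algebra of $\mathbb P^2$. It has three arrows from $1$ to $2$ and three from $2$ to $3$, subject to the commutativity relations. The points of $\mathbb P^2$ give a two-parameter family of stable modules of dimension vector $(1,1,1)$. Distinct members correspond to skyscraper sheaves with disjoint supports, so they have no extensions. Lemma~\ref{lem:embed} therefore cannot be applied to this family.

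It does apply to their factor modules of dimension vector $(1,1,0)$. These are stable modules over the $3$-Kronecker algebra, and any two of them have a nonzero extension. Sections~\ref{sec:min} and~\ref{sec:wild} supply modules playing this role over an arbitrary algebra.

\subsection{Example 2}

The algebra $\Lambda_2$ has two vertices, two arrows and four loops. Its two-parameter family of bricks has $k^2$ at each vertex, with
$$
a_0=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad
b_0=\begin{pmatrix}\lambda&0\\0&q\lambda\end{pmatrix},\qquad
a_1=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
b_1=\begin{pmatrix}0&0\\ \nu&0\end{pmatrix},
$$
for $\lambda\in k^\times$ and $\nu\in k$. These modules are semistable for the weight $(1,-1)$. Their stable composition factors are the regular Kronecker bricks with parameters $\lambda$ and $q\lambda$. Thus the moduli space of semistable modules does not detect $\nu$.

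\subsection{Example 3}

Modify $\Lambda_2$ by using three generators of level one instead of two, with the same relations. The proof of Lemma~\ref{lem:brick1} is unchanged, so the resulting algebra is stably tame and $E$-tame. However, $B(\lambda,-)$ is now a fully faithful exact functor from the modules over the $3$-Kronecker algebra, so the algebra is strictly wild. Hence the converse of Corollary~\ref{cor:main} fails, and condition (a) alone does not characterize case (W).

\begin{thebibliography}{99}

\bibitem{air} T. Adachi, O. Iyama and I. Reiten, \emph{$\tau$-tilting theory}, Compos. Math. \textbf{150} (2014), 415--452.

\bibitem{asai} S. Asai, \emph{The wall-chamber structures of the real Grothendieck groups}, Adv. Math. \textbf{381} (2021), 107615.

\bibitem{ai} S. Asai and O. Iyama, \emph{Semistable torsion classes and canonical decompositions in Grothendieck groups}, Proc. Lond. Math. Soc. \textbf{129} (2024).

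\bibitem{bd} L. Bodnarchuk and Yu. Drozd, \emph{One class of wild but brick-tame matrix problems}, J. Algebra \textbf{323} (2010), 3004--3019.

\bibitem{bst} T. Br\"ustle, D. Smith and H. Treffinger, \emph{Wall and chamber structure for finite-dimensional algebras}, Adv. Math. \textbf{354} (2019), 106746.

\bibitem{bhm} A. B. Buan, E. J. Hanson and B. R. Marsh, \emph{Lifting $\tau$-exceptional sequences}, arXiv:2610.34398.

\bibitem{cc} A. T. Carroll and C. Chindris, \emph{Moduli spaces of modules of Schur-tame algebras}, Algebr. Represent. Theory \textbf{18} (2015), 961--976.

\bibitem{cb} W. Crawley-Boevey, \emph{On homomorphisms from a fixed representation to a general representation of a quiver}, Trans. Amer. Math. Soc. \textbf{348} (1996), 1909--1919.

\bibitem{dij} L. Demonet, O. Iyama and G. Jasso, \emph{$\tau$-tilting finite algebras, bricks, and $g$-vectors}, Int. Math. Res. Not. (2019), 852--892.

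\bibitem{df} H. Derksen and J. Fei, \emph{General presentations of algebras}, Adv. Math. \textbf{278} (2015), 210--237.

\bibitem{drozd} Yu. A. Drozd, \emph{Tame and wild matrix problems}, in: Representation Theory II, Lecture Notes in Math. \textbf{832}, Springer, 1980, 242--258.

\bibitem{fei} J. Fei, \emph{Tropical $F$-polynomials and general presentations}, J. Lond. Math. Soc. \textbf{107} (2023), 2079--2120.

\bibitem{gs} P. Gille and T. Szamuely, \emph{Central Simple Algebras and Galois Cohomology}, Cambridge University Press, 2006.

\bibitem{iqs} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, \emph{Non-commutative Edmonds' problem and matrix semi-invariants}, Comput. Complexity \textbf{26} (2017), 717--763.

\bibitem{king} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

\bibitem{mp} K. Mousavand and C. Paquette, \emph{A proof of the second brick-Brauer--Thrall conjecture for $E$-infinite algebras}, arXiv:2609.31417.

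\bibitem{py} P.-G. Plamondon and T. Yurikusa, \emph{Tame algebras have dense $g$-vector fans}, with an appendix by B. Keller, Int. Math. Res. Not. (2023), 2701--2747.

\bibitem{ringel} C. M. Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra \textbf{41} (1976), 269--302.

\bibitem{schofield} A. Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. \textbf{65} (1992), 46--64.

\end{thebibliography}

\end{document}
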